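\documentclass[oneside,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Automorphism groups of shifts of finite type]{On finite quotients and isomorphisms of automorphism groups of shifts of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

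\begin{abstract}
We prove a form of the double commutator lemma for finite quotients of the automorphism group of a mixing shift of finite type. It singles out the actions on periodic orbits in group theoretic terms. It follows that full shifts on alphabets of different sizes have non-isomorphic automorphism groups, which answers a question of Boyle, Lind and Rudolph. We go on to show that two mixing shifts of finite type have isomorphic automorphism groups if and only if they are flip conjugate.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be an infinite mixing shift of finite type (SFT) with shift map $\sigma$. Its \emph{automorphism group} $\Aut(X)$ consists of the homeomorphisms of $X$ that commute with $\sigma$. For a full shift this is the group of reversible cellular automata, studied by Hedlund \cite{Hed69}. In general $\Aut(X)$ is countable and residually finite \cite{BLR88}, its center is generated by $\sigma$ \cite{Ryan}, and it contains the automorphism group of every full shift \cite{KR90}.

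Two shifts are \emph{flip conjugate} if some homeomorphism $\Phi$ between them satisfies $\Phi\sigma=\sigma^{\pm1}\Phi$. Such shifts have isomorphic automorphism groups. The problem of the converse was raised by Boyle, Lind and Rudolph \cite{BLR88}, who asked in particular whether the groups of the full $2$-shift and the full $3$-shift are isomorphic; see also \cite{Boy08}. Roots of the center distinguish the $2$-shift from the $4$-shift, but not from the $3$-shift. More is known for the larger \emph{stabilized} group $\bigcup_n\Aut(X,\sigma^n)$ of \cite{HKS22}. Schmieding \cite{Sch22} classified the stabilized groups of full shifts, and Epperlein and Schmieding \cite{ES} realized their isomorphisms on periodic points and on chain recurrent subshifts. To our knowledge the question for $\Aut(X)$ itself has remained open.

Our approach comes from the double commutator lemma for invariant random subgroups, due to Zheng \cite[Theorem 1.2]{Zhe19}. It says that a non-trivial ergodic invariant random subgroup of a countable group of homeomorphisms of a second countable Hausdorff space almost surely contains the derived subgroup of a rigid stabilizer. The proof plays the commutation of rigid stabilizers of disjoint sets against a finiteness forced by invariance. For topological full groups, where rigid stabilizers contain large simple groups, it shows that the subgroup contains the alternating full group of the complement of its fixed point set.

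The action of $\Aut(X)$ on $X$ has no rigid stabilizers to work with, since an automorphism that fixes a non-empty open set pointwise is trivial. We replace them by groups which rewrite a word only when it appears in a prescribed context. A normal subgroup of finite index contains these groups for all contexts away from a finite set (Lemma \ref{support}). Large simple groups force the exceptional contexts to be periodic, and a periodic context can be displaced from itself. This leads to the following statement.

Let $Q_k=Q_k(X)$ be the set of $\sigma$-orbits of cardinality $k$, and let $\rho_k:\Aut(X)\to\Sym(Q_k)$ be the natural action. Let $K_J$ be the pointwise stabilizer of all points of period at most $J$.

\begin{theorem}[Double commutator lemma for finite quotients]\label{quotients}
Let $X$ be a mixing SFT. There is a subgroup $A\cong\Alt(35)$ of $\Aut(X)$ such that every surjection $\theta$ from $\Aut(X)$ onto a finite group $F$ with $\theta(A)\neq1$ has the following properties.
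\begin{description}
\item[(i)] There are $J\in\mathbb N$ and subgroups $S_0,S_1\cong\Alt(5)$ of $F$ such that $S_0$ commutes with every $\theta(K_J)$-conjugate of $S_1$.
\item[(ii)] If $F$ is almost simple, then $\theta$ factors through $\rho_k$ for some $k$.
\end{description}
\end{theorem}

\subsection*{Applications to periodic orbits}

An isomorphism of automorphism groups transports the quotients $\rho_k$, and Theorem \ref{quotients} identifies the result.

\begin{corollary}\label{orbits}
Let $X,X'$ be mixing SFTs and $\Psi:\Aut(X)\to\Aut(X')$ an isomorphism. For every large $k$ there is a $\Psi$-equivariant bijection $\beta:Q_k(X)\to Q_k(X')$. In particular $X$ and $X'$ have the same entropy, and the full shifts on $m$ and $n$ letters have isomorphic automorphism groups only if $m=n$.
\end{corollary}

\subsection*{Applications to the isomorphism problem}

The bijections $\beta$ turn out to be induced by a block code.

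\begin{theorem}\label{main}
Let $X,X'$ be mixing SFTs and $\Psi:\Aut(X)\to\Aut(X')$ an isomorphism. There are a flip conjugacy $\Phi:X\to X'$ and a homomorphism $\chi:\Aut(X)\to\Z$ such that
\[
\Psi(g)=\sigma^{\chi(g)}\,\Phi g\Phi^{-1}\qquad\text{for all }g\in\Aut(X).
\]
Hence $\Aut(X)\cong\Aut(X')$ if and only if $X$ and $X'$ are flip conjugate.
\end{theorem}

The difficulty is continuity. We obtain it by editing a configuration of length $n$ with automorphisms whose word length, in a fixed finitely generated subgroup, is polynomial in $\log n$. Such a bound is preserved by $\Psi$. Several of the tools used for this are known. Markers go back to \cite{Hed69,BLR88} and conveyor belts to \cite{KR90}. The construction of long control conditions by commutators is Barrington's \cite{Bar89}, and was applied to cellular automata by Salo \cite{Sal22}. Kopra \cite{Kop20} used gliders over a periodic background to compute centralizers in $\Aut(X)$.

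\subsection*{Organization of the paper}
Section \ref{sec:slots} introduces the substitutes for rigid stabilizers. Theorem \ref{quotients} and Corollary \ref{orbits} are proved in Section \ref{sec:quotients}. Section \ref{sec:subshifts} extends $\beta$ to subshifts, and Section \ref{sec:iso} proves Theorem \ref{main}. Three combinatorial lemmas are proved in the appendix.

\section{Slots and their rigid stabilizers}\label{sec:slots}

\subsection{Conventions}
We present $X$ as the edge shift of a primitive graph with Perron eigenvalue $\lambda>1$, with $(\sigma x)_i=x_{i+1}$, and write $G=\Aut(X)$. Words are finite paths. Two words are \emph{parallel} if they have the same length and the same end vertices. A \emph{border} of a word is a non-empty proper prefix which is also a suffix. An automorphism $g$ has \emph{radius} at most $r$ if $(gx)_0$ depends only on $x_{[-r,r]}$.

We use the following standard facts from \cite{LM95}. For large $n$ the number of paths of length $n$ between two given vertices is comparable to $\lambda^n$, and $|Q_k|\sim\lambda^k/k$. A proper subshift of an irreducible SFT has smaller entropy. Krieger's marker lemma provides, for each subshift and each $R$, a clopen set $M$ such that $M,\sigma M,\ldots,\sigma^{R-1}M$ are disjoint and every orbit missing $M$ is periodic of period less than $R$.

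\subsection{Slot systems}

\begin{definition}
Let $C\subseteq X$ be clopen, $I\subset\Z$ a finite interval, and $S$ a group of permutations of $\{x_I:x\in C\}$ which sends each word to a parallel word. The \emph{slots} of $x\in X$ are the intervals $i+I$ with $\sigma^ix\in C$. To \emph{refill} $x$ is to apply an arbitrary element of $S$ in each slot. We call $(C,I,S)$ a \emph{slot system} if the slots of each point are disjoint and are unchanged by refilling.

A locally constant function $f$ on $C$ is \emph{admissible} if its values $f(\sigma^ix)$ at the slots are unchanged by refilling. A subset of $C$ is admissible if its indicator function is.
\end{definition}

An admissible $f:C\to S$ defines an automorphism $[f]$, which applies $f(\sigma^ix)$ in the slot $i+I$. The map $f\mapsto[f]$ is a homomorphism. For an admissible set $U$, let $s_U$ be the automorphism given by the function equal to $s$ on $U$ and to $1$ elsewhere. The groups $S_U=\{s_U:s\in S\}$ play the role of rigid stabilizers: they commute when the sets are disjoint.

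\begin{example}[Markers]\label{markers}
Let $V$ be a set of parallel words which agree outside a fixed subinterval, the \emph{window}. Suppose that whenever words of $V$ occur at two different positions, the window of each occurrence is disjoint from the other occurrence. Then the windows are the slots of a slot system, for any $S\le\Sym(V)$. Indeed, a new occurrence created by refilling would meet the window of an old one. We regard $\Sym(V)$ as a subgroup of $G$ by means of the constant functions.
\end{example}

\begin{example}[Circular codes]\label{codes}
A \emph{circular code} is a set $\cW$ of closed paths of the same length $k$, based at the same vertex, such that the sets $\sigma^i\cW^\Z$, $0\le i<k$, are disjoint. Let $Y_\cW$ be their union, and put
\[
C_L=\{x:\ x_{[-Lk,(L+1)k)}\in\cW^{2L+1}\}.
\]
By compactness, two concatenations of words of $\cW$ with a long enough overlap are aligned modulo $k$. Hence $(C_{L_0},[0,k),S)$ is a slot system for large $L_0$ and any $S\le\Sym(\cW)$, and $C_L$ is admissible for $L\ge L_0$. We write $S^{(L)}$ for $S_{C_L}$.
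\end{example}

\begin{lemma}\label{support}
Let $(C,I,S)$ be a slot system with $S$ non-abelian and simple, and let $\theta$ be a homomorphism from $G$ to a finite group. There is a finite set $E\subseteq C$ such that, for admissible $f:C\to S$, we have $\theta[f]=1$ if and only if $f$ is trivial on $E$.
\end{lemma}

\begin{proof}
Call an admissible set $U$ null if $\theta(S_U)=1$. Suppose that $\theta[f]=1$ and that $f$ equals $s\neq1$ on an admissible set $U$. The commutator of $[f]$ and $t_U$ is $[s,t]_U$, so $U$ is null by simplicity. It follows that the null sets form an ideal in the Boolean algebra of admissible sets, and that $\theta[f]=1$ exactly when $\{f\ne1\}$ is null.

Disjoint sets which are not null give commuting, hence distinct, non-abelian subgroups $\theta(S_U)$. So the quotient Boolean algebra is finite. Each of its atoms defines an ultrafilter of admissible sets, and by compactness the members of this ultrafilter have a common point. Let $E$ consist of one such point for each atom.
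\end{proof}

We call $E$ a \emph{support} of $\theta$ for the slot system.

\subsection{Generic orbits}
View an orbit in $Q_k$ as a cyclic word. Call it \emph{generic} if no word of length $\lfloor k/10\rfloor$ occurs in it at two different positions. The next lemma is proved in the appendix; part (iii) is due to \cite{BLR88}.

\begin{lemma}\label{generic}\leavevmode
\begin{description}
\item[(i)] The proportion of generic orbits in $Q_k$ tends to $1$.
\item[(ii)] Fix $N$. For large $j$, every generic orbit in $Q_j$ is the orbit of $p^\infty$ for a closed path $p$ belonging to a set $W$ of $N$ parallel words with two properties. First, distinct occurrences of words of $W$ are disjoint. Second, let $\mu(x)\subseteq\Z$ be the set of positions where these occurrences start in $x$. Then every $x\in X$ can be changed inside any given interval of length $3j$ without changing $\mu(x)$.
\item[(iii)] The map $\rho_k$ is onto $\Sym(Q_k)$ for large $k$.
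\end{description}
\end{lemma}

\section{Finite quotients in connection to periodic orbits}\label{sec:quotients}

In this section $W$ is a set as in Lemma \ref{generic}(ii) with $N=35$, and $A=\Alt(W)\le G$. We fix a surjection $\theta:G\to F$ onto a finite group with $\theta(A)\neq1$.

\subsection{From finite quotients to circular codes}
Let $\cW$ be a circular code with at least five words. By Lemma \ref{support}, the group $\theta(\Alt(\cW)^{(L)})$ does not depend on $L$ for large $L$. Call $\cW$ \emph{visible} if this group is non-trivial.

\begin{proposition}\label{visible}
There is a circular code with at least $35$ words all of whose five-element subsets are visible.
\end{proposition}

\begin{proof}
We first find a visible code. Take a point $x$ in a support of $\theta$ for the marker system of $W$ with group $A$, and put $\omega=\mu(x)$. The sets
\[
U_n=\{y:\ \mu(y)\cap[-n,n]=\omega\cap[-n,n]\}
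\]
are admissible and contain $x$, so $\theta(A_{U_n})\neq1$ for all $n$.

Suppose that $\omega$ is not periodic. Let $I=[-t,t]$ and $I^+=[-t-j,t+j]$. Choose $n\ge t+j$ so large that visits to $U_n$ are more than $|I^+|$ apart. Call two words $y_{I^+}$ with $y\in U_n$ equivalent if they agree off $I$. Exchanging equivalent words does not change $\mu$. So the product $S$ of the alternating groups of the classes defines a slot system $(U_n,I^+,S)$, and $S_{U_n}$ contains $A_{U_n}$. Changes that preserve $\mu$ can be made independently in intervals which are $j$ apart. By Lemma \ref{generic}(ii), every class therefore has at least $2^{\lfloor|I|/4j\rfloor}$ elements. For large $t$ the factors of $S$ are simple groups larger than $F$. Thus $\theta(A_{U_n})=1$, a contradiction.

Let $k$ be the least period of $\omega$ and $\cW=\{y_{[0,k)}:\mu(y)=\omega\}$. Each of these words begins with a word of $W$. Hence $\cW^\Z=\mu^{-1}(\omega)$, and $\cW$ is a circular code with at least $35$ words. The group $A$ embeds in $\Alt(\cW)$ by acting on prefixes. In the slot system of Example \ref{codes} refilling preserves $\mu$, so $U_{(L+1)k}$ is an admissible subset of $C_L$. By Lemma \ref{support} we get $\theta(A^{(L)})\ne1$. So $\cW$ is visible.

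Visible codes have at most $|F|$ words. From now on let $\cW$ be a visible code of maximal cardinality, and $k$ the length of its words. Let $\cV\subset\cW$ have five elements. Since $\Alt(\cW)$ is simple, $\theta$ is non-trivial on $\Alt(\cV)_{C_L}$ for all large $L$. So a support of $\theta$ for $(C_{L_0},[0,k),\Alt(\cV))$ contains a point $x\in\cW^\Z$. Let $P_i\in\{\cV,\cW\setminus\cV\}$ be the set containing the $i$-th block of $x$, and put
\[
U'_L=\{y:\ y_{[ik,(i+1)k)}\in P_i\text{ for }|i|\le L\}.
\]
These sets are admissible and $\theta(\Alt(\cV)_{U'_L})\neq1$. In particular $P_0=\cV$.

Suppose that $(P_i)$ is not periodic. For any $s$ and all large $L$, the set $U'_L$, the interval $[0,sk)$ and the group $\Alt(P_0\cdots P_{s-1})$ form a slot system. This group contains $\Alt(\cV)$, acting on the first block. It is killed by $\theta$ when $s$ is large, a contradiction.

So $(P_i)$ has a least period $s$, and $P_0\cdots P_{s-1}$ is a circular code. It is visible, because its sets $C_L$ are admissible for the present system and contain $x$. If $s>1$ it has at least $5(|\cW|-5)>|\cW|$ words. Therefore $s=1$ and $\cV$ is visible.
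\end{proof}

\subsection{Displacement and commutation}
Fix a code $\cW$ as in Proposition \ref{visible}, with words of length $k$. Identify $35$ of its words with $\cV\times\Z/7$, where $|\cV|=5$. For $b=0,1$ let $\cV_b=\cV\times\{b\}$ and $Y_b=Y_{\cV_b}$. The subshifts $Y_0$ and $Y_1$ are disjoint.

\begin{lemma}\label{commute}
If $g\in G$ and $gY_1\cap Y_0=\emptyset$, then $g\Alt(\cV_1)^{(L)}g^{-1}$ commutes with $\Alt(\cV_0)^{(L)}$ for large $L$.
\end{lemma}

\begin{proof}
Put $Z_1=gY_1$ and $Z_0=Y_0$. These subshifts have no common word of some length $c$. Let $r$ bound the radii of $g^{\pm1}$, and let $\alpha_1,\alpha_0$ be elements of the two groups. A \emph{zone} of $\alpha_1$ in $x$ is an interval on which $g^{-1}x$ reads a word of $\cV_1^{2L+1}$, enlarged by $r$ on both sides. Define zones of $\alpha_0$ in the same way with $g=1$.

Whether an interval is a zone depends only on the word it carries, and the changes made by $\alpha_b$ are determined by its zones and their contents. After $2r$ symbols are removed at each end, a zone of $\alpha_b$ carries a word of $Z_b$. A coordinate changed by $\alpha_b$ is the center of a word of $Z_b$ of radius $Lk-2r$, both before and after the change. If $Lk>c+4r$, such a coordinate lies in no zone of $\alpha_{1-b}$, before or after the change. So each of the two maps preserves the zones of the other together with their contents, and they commute.
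\end{proof}

\begin{lemma}\label{displace}
There is $J$ such that for every $g\in K_J$ some $h\in\ker\theta$ satisfies $gY_1\cap hY_0=\emptyset$.
\end{lemma}

\begin{proof}
Write points of $(\cV\times\Z/7)^\Z\subset X$ as pairs $(y,b)$, and let $\sigma_\cV$ be the shift on $\cV^\Z$. Let $\Alt(7)\le\Sym(\cW)$ act on the second coordinate, and let $E$ be a support of $\theta$ for this group in the slot system of $\cW$. Let $E_0\subset\cV^\Z$ consist of the first coordinates of the points of $E\cap(\cV\times\Z/7)^\Z$.

Suppose $f:\cV^\Z\to\Z/7$ is continuous and vanishes on $E_0$. At every block which is the center of $2L+1$ consecutive blocks from $\cV\times\Z/7$, add to the second coordinate the value of $f$ on the first coordinates. For large $L$ this rule is admissible and trivial on $E$. It defines $h\in\ker\theta$ with
\[
h(y,0)=\big(y,(f(\sigma_\cV^iy))_{i\in\Z}\big).
\]
We have to choose $f$ so that no point $h(y,0)$ lies in $Z=gY_1$.

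Choose $n_1$ larger than the periods of the periodic points in $E_0$, and such that $k5^n<7^n$ for $n>n_1$. Put $J=kn_1$ and let $g\in K_J$. The entropy of $\sigma^k$ on $Z$ is $\log5$. So there is a word $u$ over $\Z/7$ which does not occur in $b$ for any $(y,b)\in Z$. Fix $R>\max\{n_1,(|E_0|+1)|u|\}$, and let $\Pi$ be the finite set of points of $\cV^\Z$ of period less than $R$.

We first define $f$ on $\Pi$. If $y$ has least period $n\le n_1$, set $f(y)=0$. Then $(y,0)\in Y_0$ is fixed by $g$, so it is not in $Z$. If $n_1<n<R$, note that $\sigma^{kn}$ has only $k5^n$ fixed points in $Z$. So $f$ can be defined on the orbit of $y$ in such a way that $h(y,0)\notin Z$.

Next take $M\subset\cV^\Z$ from the marker lemma. For $0\le i<R$, let $f$ be the $i$-th letter of $uuu\cdots$ on $\sigma_\cV^iM$. These sets miss $\Pi$. Extend $f$ continuously. Finally, reset $f$ to $0$ on clopen neighborhoods of the non-periodic points of $E_0$, chosen to miss $\Pi$ and to have return times larger than $R$. The orbit of any $y\notin\Pi$ visits $M$. At most $|E_0|$ of the following $R$ values were reset, so a copy of $u$ survives and $h(y,0)\notin Z$.
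\end{proof}

\begin{proof}[Proof of Theorem \ref{quotients}]
(i) Let $S_b$ be the eventual value of $\theta(\Alt(\cV_b)^{(L)})$. It is isomorphic to $\Alt(5)$ by Proposition \ref{visible}. Given $g\in K_J$, take $h$ from Lemma \ref{displace} and apply Lemma \ref{commute} to $h^{-1}g$.

(ii) Let $M$ be the socle of $F$. It is simple, has trivial centralizer, and lies in every non-trivial normal subgroup. If $\theta(K_J)\neq1$, then $S_0$ centralizes $[M,S_1]=M$ by (i), which is impossible. So $\theta(K_J)=1$.

Suppose that $\theta(\ker\rho_k)\supseteq M$ for all $k\le J$. Taking iterated commutators shows that the image of $N=\bigcap_{k\le J}\ker\rho_k$ contains $M$. But $N$ acts by rotations on each orbit of period at most $J$, so $N/K_J$ is abelian. Hence $\theta(\ker\rho_k)=1$ for some $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orbits}]
We mark objects attached to $X'$ by a prime. A perfect group of automorphisms which preserves a periodic orbit fixes it pointwise. Every word of $X'$ occurs in some orbit in $Q'_k$ once $k$ is large. So for large $k$ the map $\rho_k'\Psi$ is non-trivial on $A$, and it is onto $\Sym(Q'_k)$ by Lemma \ref{generic}(iii).

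By Theorem \ref{quotients} it factors through some $\rho_{l(k)}$, and $l(k)\to\infty$. Thus $\Psi$ induces an isomorphism $\Sym(Q_{l(k)})\to\Sym(Q'_k)$, which comes from a bijection $Q_{l(k)}\to Q'_k$.

The same holds for $\Psi^{-1}$. The sequences $|Q_k|$ and $|Q'_k|$ are eventually strictly increasing, and they take the same values with finitely many exceptions. So $l(k)=k+c$ for large $k$. Now $\lambda^{k+c}/(k+c)\sim\lambda'^k/k$ gives $\lambda=\lambda'$ and $c=0$.
\end{proof}

\section{The induced map on subshifts}\label{sec:subshifts}

\begin{assumption}[Standing assumption]
An isomorphism $\Psi:\Aut(X)\to\Aut(X')$ is fixed, and $G$ acts on $X'$ through $\Psi$. The map $\beta$ is that of Corollary \ref{orbits}.
\end{assumption}

A \emph{test group} is a finite perfect subgroup of $G$. Its fixed point sets in $X$ and $X'$ are SFTs. It fixes an orbit $\delta$ pointwise if and only if it fixes $\beta\delta$ pointwise. If a non-periodic point $x$ is asymptotic in both directions to a periodic orbit $\delta$, we call its orbit closure $T_x$ a \emph{loop} at $\delta$.

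The next two lemmas hold for any mixing SFT and are proved in the appendix. The second is a variant of a theorem of Boyle and Krieger \cite{BK87}.

\begin{lemma}\label{separate}\leavevmode
\begin{description}
\item[(i)] If $Z\subset X$ is a subshift and $z\notin Z$ is not periodic, then some test group fixes $Z$ pointwise and moves $z$.
\item[(ii)] For large $k$, if $\delta\in Q_k$ and $T$ is a loop at another orbit, then some test group fixes $T$ pointwise and moves $\delta$.
\end{description}
\end{lemma}

\begin{lemma}\label{shift}
Let $Y\subseteq X$ be an infinite irreducible SFT, and suppose that $j=1$ or that $Y$ is mixing. Let $\psi:Y\to X$ be continuous with $\psi\sigma^j=\sigma^{\pm j}\psi$. If $\psi$ maps all but finitely many periodic orbits of $Y$ into themselves, then $\psi$ is a power of $\sigma$.
\end{lemma}

We give the set of subshifts its usual compact topology: $T_n\to T$ if, for each $r$, the words of length $r$ in $T_n$ are eventually those of $T$. The $r$-th \emph{Markov approximation} of $T$ is the SFT defined by these words. Let $\cK(X)$ be the set of infinite subshifts all of whose Markov approximations are irreducible.

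\begin{fact}\label{chain}
The members of $\cK(X)$ are the limits of periodic orbits whose periods tend to infinity. The union of two members is a member if and only if they meet. The forward and backward limit sets of a point are periodic orbits or members of $\cK(X)$. Loops are minimal elements of $\cK(X)$. Non-periodic points are dense in every $T\in\cK(X)$.
\end{fact}

\begin{proof}
The first four statements are read off the graphs of words of length $r$. For the first, use long primitive closed paths through all edges. For the last, let $\delta\subset T$ be a periodic orbit. By irreducibility, $T$ has arbitrarily long words which follow $\delta$ and leave it at the last letter. A limit gives a non-periodic point of $T$ containing all words of $\delta$.
\end{proof}

\begin{proposition}\label{partner}
There is a $G$-equivariant homeomorphism $T\mapsto T'$ from $\cK(X)$ to $\cK(X')$ with the following properties.
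\begin{description}
\item[(i)] If periodic orbits $\delta_n$ converge to $T$, then $\beta\delta_n\to T'$. The same test groups fix $T$ and $T'$ pointwise.
\item[(ii)] The map and its inverse preserve inclusion, disjointness, and unions of members that meet.
\item[(iii)] For all but finitely many periodic orbits $\delta$, the inclusion $\delta\subset T$ implies $\beta\delta\subset T'$, and distinct loops $T_1,T_2$ at $\delta$ satisfy $T_1'\cap T_2'=\beta\delta$.
\end{description}
\end{proposition}

\begin{proof}
Let $\delta_n\to T$, and let $T'$ be a limit point of $(\beta\delta_n)$. Fixed point sets of test groups are SFTs, so the same test groups fix $T$ and $T'$. By Lemma \ref{separate}(i) and Fact \ref{chain}, a member of $\cK$ lies in a subshift $Z$ if and only if it is fixed by every test group that fixes $Z$. So $T'$ is determined by $T$, and inclusions and unions are preserved. The construction is symmetric in $X$ and $X'$, and continuity follows by a diagonal argument. Disjointness is preserved by Fact \ref{chain}. This proves (i) and (ii).

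Choose $k_0$ so that $\beta$ is defined, and Lemma \ref{separate}(ii) holds, for all periods $k\ge k_0$. Let $T_1$ be a loop at an orbit $\delta$ of period at least $k_0$. By that lemma, the only orbit of period at least $k_0$ that can lie in $T_1'$ is $\beta\delta$. Loops at different orbits have disjoint images. So, after discarding finitely many $\delta$, no orbit of smaller period lies in the image of a loop at $\delta$.

If $T_2$ is another loop at $\delta$, then $T_1'\cap T_2'$ is non-empty and contains no member of $\cK(X')$. Both limit sets of each of its points are therefore $\beta\delta$. As it contains no loop, it equals $\beta\delta$.

In particular $\beta\delta\subset T_1'$. Since $T_1'$ is minimal in $\cK(X')$, every non-empty subshift of $T_1'$ contains $\beta\delta$. If $\delta\subset T$, then $T$ meets $T_1$, so $T'$ meets $T_1'$ and contains $\beta\delta$.
\end{proof}

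\section{Applications to the isomorphism problem}\label{sec:iso}

Fix a large $j$ and an orbit $\gamma\in Q_j$ such that both $\gamma$ and $\gamma'=\beta\gamma$ are generic. This is possible by Lemma \ref{generic}(i). We may assume that Proposition \ref{partner}(iii) holds for $\gamma$, and for $\gamma'$ with $X$ and $X'$ exchanged. To \emph{reverse} $X'$ is to read it from right to left, which replaces its shift by the inverse.

Let $H$ be the set of non-periodic points asymptotic to $\gamma$ in both directions. For $x\in H$, let $(-\infty,e_-(x))$ and $[e_+(x),\infty)$ be the maximal half-lines on which $x$ agrees with points of $\gamma$. We call these two points the \emph{tails} of $x$. Put $|x|=e_+(x)-e_-(x)$, and note that $|x|>-j$.

Suppose the right tail of $x$ is the left tail of $y$, and the \emph{gap} $e_-(y)-e_+(x)$ is at least $2j$. Then $x*y\in H$ denotes the point equal to $x$ on $(-\infty,e_-(y))$ and to $y$ on $[e_+(x),\infty)$. If $g\gamma=\gamma$ and the gap exceeds $2j$ by twice the radius of $g$, then $g(x*y)=gx*gy$. We use the same notation in the set $H'\subset X'$ attached to $\gamma'$.

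For $x\in H$ and $x'\in H'$ write $x\approx x'$ if $(T_x)'=T_{x'}$. In that case each of the two points determines the orbit of the other, and $gx\approx gx'$ whenever $g\gamma=\gamma$. Say that $g$ is \emph{idle} at $x$ if it is a product of elements of test groups that fix $x$. Such a $g$ fixes $(T_x)'$ pointwise.

The proof of Theorem \ref{main} has five steps.

\medskip
\textbf{Step I} (Gates and heads).
Let $B=\Z/19$. Take $p\in W$ for $\gamma$ as in Lemma \ref{generic}(ii), and identify $W$ with $B^4$ so that $p=0$. Think of a word of $W$ as an upper and a lower cell, each carrying one symbol on each of two \emph{belts}. In a maximal run of consecutive words of $W$, order the upper cells from left to right and the lower cells from right to left, and join the two rows at the ends of the run, if it has any. Let $\tau_1,\tau_2\in G$ move the respective belts by one cell in this order.

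We need finitely many further generators. A \emph{signal} is a word $q\in W$ whose only non-zero symbol is in the upper cell of belt $2$ and is different from $1$. There are $17$ signals. Let $\cD$ be a set of five parallel paths of length $2j$ starting at the base vertex of $p$, and let $c$ be a path of length $j$ that can follow them. The words $dc$, $d\in\cD$, contain at most $15$ words of $W$, so some signal $q$ occurs in none of them. The words $qdc$ then contain $q$ only as a prefix. By Example \ref{markers}, with window $d$, they define a test group $\Alt(\cD)$. Let $\Gamma$ be the finitely generated group generated by $\tau_1,\tau_2$, $\Sym(W)$, all these test groups, and their mirror images built from words $cdq$.

A \emph{key} is a word $m$ over $B$ of length at least $2$ whose first and last letters are non-zero. A point \emph{avoids} $m$ if $m$ cannot be read on any of its belts. A \emph{gate} with key $m$ and offset $d\in\Z$ applies some $\pi\in\Alt(B)$ to one belt, at all cells lying $d$ steps after the start of an occurrence of $m$ on the other belt. As $\pi$ varies we get a test group which fixes every point avoiding $m$.

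\begin{lemma}\label{gates}
A gate with key $m$ and offset $d$ has radius $O(|m|^2+|d|)$ both on $X$ and on $X'$.
\end{lemma}

\begin{proof}
It suffices to bound its word length in $\Gamma$. Allow $m$ to be any word. If $|m|=1$ and $d=0$, the gate lies in $\Sym(W)$. Conjugation by $\tau_1$ or $\tau_2$ changes the offset by one. The commutator of the gates with data $(m_1,0,\pi_1)$ and $(m_2,-|m_1|,\pi_2)$ is the gate $(m_1m_2,0,[\pi_1,\pi_2])$. Every element of $\Alt(B)$ is a commutator \cite{Ore51}. So the maximal length $\ell(n)$ for $|m|\le n$ and $d=0$ satisfies $\ell(2n)\le4\ell(n)+4n$, whence $\ell(n)=O(n^2)$.
\end{proof}

A \emph{head} with key $m$ is a point of $Y_W$ which has $m$ written in consecutive upper cells of belt $1$, and zeros elsewhere. Let $h,\tilde h$ be heads with keys $m,\tilde m$ and the same tails. We convert $h$ into $\tilde h$ in four moves: copy $m$ to belt $2$, erase it from belt $1$, write $\tilde m$ on belt $1$, and erase belt $2$. This \emph{converter} is a product of $O(|m|+|\tilde m|)$ gates with keys $m$ or $\tilde m$. It is idle at every point avoiding both keys. Its radii on $X$ and $X'$ are polynomially bounded in $|m|$, $|\tilde m|$ and the distance between the heads. The converter from $h$ to $\sigma^{-j}h$ is the \emph{mover} of $h$; it moves $h$ to the right by $j$.

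\medskip
\textbf{Step II} (Two bodies on a circle).
Here we use that $\beta$ preserves periods.

\begin{lemma}\label{bodies}
Let $h$ be a head, and let $x\in H$ avoid its key. There are $h',x'\in H'$ with $h\approx h'$ and $x\approx x'$ such that, after reversing $X'$ if necessary,
\[
\sigma^nh*x\approx\sigma^nh'*x',\qquad x*\sigma^{-n}h\approx x'*\sigma^{-n}h',
\]
each for all large $n$ for which its left side is defined. The mover of $h$ sends $h'$ to $\sigma^{-j}h'$. Whether $X'$ must be reversed depends only on $h$.
\end{lemma}

\begin{proof}
Let $g$ be the mover of $h$. It fixes $T_x'$ pointwise. It acts as $\sigma^{-j}$ on some Markov approximation $Y$ of $T_h$. By Proposition \ref{partner} and compactness, $\beta^{-1}$ maps all but finitely many periodic orbits of a sufficiently fine Markov approximation of $T_h'$ into $Y$. So $g$ preserves those orbits. By Lemma \ref{shift}, it acts on $T_h'$ as $\sigma^{-s}$ for some $s$. Since $T_x'\cap T_h'=\gamma'$, the integer $s$ is a multiple of $j$.

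Place $h$ and $x$ on a circle, with gap $a$ from $h$ to $x$ and gap $b$ from $x$ to $h$. For large $a,b$ in suitable residue classes modulo $j$, this gives distinct periodic orbits $\delta(a,b)$. The key occurs once, so the least period is $k=|h|+|x|+a+b$. We have
\[
g\,\delta(a,b)=\delta(a-j,b+j),\qquad \beta\delta(a,b)\to T_x'\cup T_h'\quad\text{as }a,b\to\infty.
\]

Call a position of $\beta\delta(a,b)$ a \emph{defect} if the word of radius $j$ around it is not a word of $\gamma'$. As $T_x'\cap T_h'=\gamma'$, there is $r_0$ such that the word of radius $r_0$ around a defect cannot belong to both $T_x'$ and $T_h'$. So for $a,b\ge a_0$, with $a_0$ large, every defect has a well-defined type, $x$ or $h$, and both types occur. Moreover, defects of different types are then much further apart than $r_0$, $|s|$ and the radius of $g$. Group consecutive defects of the same type into maximal \emph{packets}. Then $g$ leaves the $x$-packets in place and translates the $h$-packets by $s$. The orbits $\delta(a,b)$ are distinct, so $s\neq0$.

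Fix $k$, start with the least allowed $b\ge a_0$, and apply $g$ as long as $a\ge a_0$. This takes $(k-C)/j$ steps, where $C$ does not depend on $k$. No two packets meet during these steps. So at the start each $h$-packet has in front of it a stretch without defects of length at least $|s|(k-C)/j$. These stretches are disjoint, and the circle has length $k$. For $k>2C$ it follows that $|s|=j$, that there is exactly one packet of each type, and that at the start both packets lie in an arc of length at most $C$. Reverse $X'$ if $s=-j$.

There are now only finitely many possible packets. Take a pair that occurs for infinitely many $k$, and extend its members by their periodic tails to points $h',x'\in H'$. Letting $a,b\to\infty$ gives $T_{h'}=T_h'$ and $T_{x'}=T_x'$. Thus the same pair occurs for all large $k$. So $\beta\delta(a,b)$ consists of $h'$ and $x'$ with gaps $a+u$ and $b+v$, where $u,v$ are bounded, depend only on $k$, and satisfy
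\[
u+v+|h'|+|x'|=|h|+|x|.
\]
For fixed $a$ and $b\to\infty$, the orbits $\delta(a,b)$ converge to the loop of the point $\sigma^nh*x$ with gap $a$. Their images converge too, so $u$ and $v$ are eventually constant.

Shift $x'$ so that $e_-(x')-e_+(h')=e_-(x)-e_+(h)+u$. This gives the first relation. The displayed identity then yields $e_-(h')-e_+(x')=e_-(h)-e_+(x)+v$. Fixing $b$ and letting $a\to\infty$ gives the second relation.
\end{proof}

\textbf{Step III} (A common alignment).
Let $o\in Y_W$ be a point whose only non-zero symbol is a $1$ in an upper cell of belt $2$. It avoids all keys and contains no signal.

\begin{proposition}\label{align}
After reversing $X'$ if necessary, there are $\sigma$-equivariant maps $\varphi:H\to H'$ and $h\mapsto\hat h$ from heads to $H'$, with $x\approx\varphi x$ and $h\approx\hat h$, and a polynomial $P$, such that the following hold for every head $h$ with key $m$.
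\begin{description}
\item[(i)] $|e_\pm(\hat h)-e_\pm(h)|\le P(|m|)$, and the mover of $h$ sends $\hat h$ to $\sigma^{-j}\hat h$.
\item[(ii)] If $x$ avoids $m$, the point $h*x$ is defined, and $e_+(h)+P(|m|)\le\min\{e_-(x),e_-(\varphi x)\}$, then $h*x\approx\hat h*\varphi x$. The mirror statement holds for $x*h$.
\end{description}
\end{proposition}

\begin{proof}
Put a head $h$ far to the left of $o$, and apply a converter $t$ from $h$ to another head. In $X'$ the map $t$ fixes the partner of $o$ and leaves the partner of the head on the same side of it. So all heads require the same orientation in Lemma \ref{bodies}, and we fix it.

Choose $o'$ with $o\approx o'$. Let $\hat h$ be the point $h'$ given by Lemma \ref{bodies} for the pair $(h,o)$, normalized so that the partner of $o$ is $o'$. The map $h\mapsto\hat h$ is $\sigma$-equivariant. If $h$ is far to the left, then $t\hat h*o'$ and $\widehat{th}*o'$ lie in one orbit and have the same right end. Hence $t\hat h=\widehat{th}$.

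Given $x\in H$, choose a head $h$ whose key it avoids. Let $\varphi x$ be the point $x'$ of Lemma \ref{bodies}, normalized by $h'=\hat h$. Applying a converter shows that $\varphi x$ does not depend on $h$. The map $\varphi$ is $\sigma$-equivariant.

Each head is obtained by a converter from a head with key $11$ that starts at the same cell. The radius of this converter is polynomial in $|m|$, which gives (i). For (ii), start with $h$ far to the left and apply its mover repeatedly in both $X$ and $X'$. This can be done as long as both gaps exceed $2j$ by twice the radius of the mover.
\end{proof}

\textbf{Step IV} (Editing one end).
Let $p^\infty$ be positioned so that $p$ occupies $[0,j)$. An \emph{edit of size} $n\ge j$ is a pair $x,y\in H$ such that both points equal $p^\infty$ on $(-\infty,0)$, they agree with each other on $[2j,\infty)$, and $e_+(x),e_+(y)\le n$. We write $\Lambda(n)$ for any quantity bounded by $C(\log n)^C$ with $C$ independent of the edit.

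Given an edit, choose five parallel paths $\cD$ including $x_{[0,2j)}$ and $y_{[0,2j)}$. Put $c=x_{[2j,3j)}$ and choose a signal $q$ as in Step I. Let $\eta\in\Alt(\cD)$ send $x_{[0,2j)}$ to $y_{[0,2j)}$. The belts of $x,y,\eta x,\eta y$ carry $O(nL)$ words of length $L$. So these four points avoid some key $m$ of length $O(\log n)$.

Let $h$ be a head with key $m$, tails $p^\infty$ and $e_+(h)\le-(|m|+3)j$. Let $\kappa$ be the gate with key $m$ which, in $h$, turns the block $[-j,0)$ into $q$. Then
\begin{equation}\label{edit}
\eta\kappa(h*x)=\kappa\eta(h*y).
\end{equation}
Indeed, on both sides $\kappa$ only writes $q$ in $[-j,0)$. On the left, this signal lets $\eta$ turn $x_{[0,2j)}$ into $y_{[0,2j)}$. All other occurrences of $q$ start in $[2j,\infty)$, where $x$ and $y$ agree.

\begin{lemma}\label{ends}
For $x\in H$ and $n=|x|+2j$ we have $|e_\pm(\varphi x)-e_\pm(x)|\le\Lambda(n)$.
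\end{lemma}

\begin{proof}
Shift $x$ so that its left tail is $p^\infty$ and $0\le e_-(x)<j$. Choose $y\ne x$ and $\cD$ as above, with no word of $\cD$ beginning with $p$. Take $h$ as above, with $-e_+(h)\ge P(|m|)$ and $-e_+(h)\le\Lambda(n)$.

The commutator $\xi=\eta^{-1}\kappa^{-1}\eta\kappa$ has radius $\Lambda(n)$ on $X'$, and it sends $h*x$ to $h*y$ by (\ref{edit}). It is idle at $x$, because $x$ and $\eta x$ avoid $m$. It is idle at $h$, because $\Alt(\cD)$ fixes $h$ and $\kappa h$. So $\xi$ fixes $\varphi x$ and $\hat h$.

If $e_-(\varphi x)$ exceeded a suitable $\Lambda(n)$, we would have $h*x\approx\hat h*\varphi x$, and $\xi$ would fix the latter point. Then $h*x$ and $h*y$ would lie in one orbit. Having the same left end, they would be equal, which is false. So $e_-(\varphi x)\le e_-(x)+\Lambda(n)$. The mirror argument gives $e_+(\varphi x)\ge e_+(x)-\Lambda(n)$.

In particular $|x'|\ge|x|-\Lambda(|x|+2j)$ whenever $x\approx x'$. This statement involves no choice of alignment or orientation, and our hypotheses on $\gamma$ and $\gamma'$ are symmetric. So it also holds with $X$ and $X'$ exchanged, which yields $|\varphi x|\le|x|+\Lambda(n)$. The three inequalities prove the lemma.
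\end{proof}

\begin{proposition}\label{local}
If $x,y$ is an edit of size $n$, then $\varphi x$ and $\varphi y$ agree on $[\Lambda(n),\infty)$. The mirror statement holds for edits at the right end.
\end{proposition}

\begin{proof}
We bring in a head from far away, and leave a copy of $o$ behind as a reference point. Let $h_0$ be a head with key $m$ and tails $p^\infty$, very far to the left. Then $h_0*z\approx\hat h_0*\varphi z$ for $z=x,y$.

Let $f$ be a gate with key $m$ such that $fh_0=o_0*h_0$, where $o_0$ is a shift of $o$. Choose the gap of size $\Lambda(n)$, large enough that $o_0*h_0\approx\varphi o_0*\hat h_0$ and that the mover acts separately on the two factors, both in $X$ and in $X'$. Then
\[
f\hat h_0=\sigma^s(\varphi o_0*\hat h_0)
\]
for some $s$. We have $|s|\le\Lambda(n)$, since $f$ has radius $\Lambda(n)$.

Now apply $f$, and then apply the mover repeatedly. By Lemma \ref{ends} we can continue until we reach a head $h$ as in (\ref{edit}) with $-e_+(h)\le\Lambda(n)$. This gives
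\[
o_0*h*z\approx w_z:=\sigma^s\varphi o_0*\sigma^s\hat h*\varphi z\qquad(z=x,y).
\]
The identity (\ref{edit}) is not affected by the presence of $o_0$. So $\eta\kappa w_x$ and $\kappa\eta w_y$ lie in one orbit. Both $\eta$ and $\kappa$ are idle at $o_0$ and have radius $\Lambda(n)$. Hence both points begin with $\sigma^s\varphi o_0$, and they are equal.

The gate $\kappa$ fixes $\varphi x$ and $\eta\varphi y$, because $x$ and $\eta y$ avoid $m$. So on $[\Lambda(n),\infty)$ the two points coincide with $\eta\varphi x$ and $\eta\varphi y$ respectively. Applying $\eta^{-1}$ finishes the proof.
\end{proof}

\textbf{Step V} (The block code).

\begin{proof}[Proof of Theorem \ref{main}]
Let $H_0$ be the set of points of $H$ both of whose tails are $p^\infty$. It is dense in $X$. For each vertex fix a path of length $j$ from the base vertex of $p$ to it, and one back, both different from $p$. For $x\in H_0$ and $n\in j\mathbb N$, let $x^{(n)}\in H_0$ be the point obtained by joining $x_{[-n,n)}$ to $p^\infty$ on both sides along these paths.

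The point $x^{(n-j)}$ is obtained from $x^{(n)}$ by one edit of size $O(n)$ at each end, up to shifts. For large $n$, the point $x^{(n)}$ is obtained from $x$ in the same way. By Proposition \ref{local}, these edits do not change the image under $\varphi$ on $[-n+\Lambda(n),n-\Lambda(n)]$. Hence there is $N$, independent of $x$, such that
\[
(\varphi x)_{[0,j)}=(\varphi x^{(N)})_{[0,j)}.
\]
The right side depends only on $x_{[-N,N)}$. So $\varphi|_{H_0}$ extends to a continuous map $\Phi:X\to X'$ commuting with $\sigma^j$.

Let $\delta\ne\gamma$ satisfy Proposition \ref{partner}(iii), and let $z\in\delta$. Define $z^{(n)}$ as above, with $n$ running through the multiples of $j|\delta|$. The loops of $z^{(n)}$ converge to some $T\in\cK(X)$ containing $\delta$. So the loops of $\Phi z^{(n)}$ converge to $T'$, which contains $\beta\delta$. Since $\Phi$ is given by a local rule, the only periodic orbits in this limit are $\gamma'$ and the orbit of $\Phi z$. Thus $\Phi\delta\subseteq\beta\delta$ for all but finitely many $\delta$.

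By symmetry there is a continuous $\Phi':X'\to X$ with $\Phi'\sigma^j=\sigma^{\pm j}\Phi'$ and $\Phi'(\beta\delta)\subseteq\delta$ for all but finitely many $\delta$. By Lemma \ref{shift}, both $\Phi'\Phi$ and $\Phi\Phi'$ are powers of the shift. So $\Phi$ is a homeomorphism.

The same lemma gives $\Phi\sigma\Phi^{-1}=\sigma^i$ for some $i$, and taking $j$-th powers shows that $i=1$. As $X'$ may have been reversed, $\Phi$ is a flip conjugacy between the original shifts.

Finally, for $g\in G$ the automorphism $\Psi(g)\Phi g^{-1}\Phi^{-1}$ preserves all but finitely many periodic orbits, so it equals $\sigma^{\chi(g)}$ for an integer $\chi(g)$. The map $\chi$ is a homomorphism because $\sigma$ is central and has infinite order.
\end{proof}

\appendix
\section{Three lemmas on words}

We use two classical facts \cite{Lot83}. Every primitive word has a rotation which is a Lyndon word, and Lyndon words have no border. Every word is a lexicographically non-increasing product of Lyndon words.

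\begin{proof}[Proof of Lemma \ref{generic}]
(i) Suppose a word of length $\lfloor k/10\rfloor$ occurs at two given positions of a closed path of length $k$. Then one occurrence is determined, letter by letter, by the rest of the path. So there are $O(k^2\lambda^{9k/10})$ such paths in all.

(ii) Choose $D$ so that any two vertices are joined by at least $N+1$ paths of length $D$. Let $p$ be a rotation of the given orbit without borders. Let $W$ consist of $p$ and $N-1$ words obtained by changing it in a central window of length $D$. Genericity has the following consequence. If a point reads $p$ on two different intervals of length $j$, apart from $s$ windows of length $D$ in total, then the intervals overlap in fewer than $(s+1)j/10+sD$ places.

Take $s=2$. For large $j$, an overlap of two words of $W$ misses both central windows. It would be a border of $p$, so there is none.

Now consider an interval of length $3j$. If it contains an occurrence of a word of $W$, replace that word by another one. Otherwise no occurrence meets its middle third. Cut the middle third into $\lfloor j/D\rfloor$ windows of length $D$, and in each window try one change. A trial fails if it creates some $w\in W$ at some position $i$. The pair $(w,i)$ determines the window, since $x$ differs from this occurrence inside the window and nowhere else. By the case $s=4$, the possible positions $i$ are more than $j/3$ apart, so there are at most $6$ of them. Thus at most $6N$ trials fail, and for large $j$ one succeeds.

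(iii) Let $\delta_1,\delta_2\in Q_k$ with $k$ large. By the count in (i) and the entropy gap for proper subshifts, some generic orbit $\delta$ visits all vertices and shares no word of length $\lfloor k/10\rfloor$ with $\delta_1$ or $\delta_2$. Represent $\delta$ and $\delta_i$ by closed paths $w$ and $w_i$ at a common vertex.

Then $\{w,w_i\}$ is a circular code. Indeed, suppose a point has two parsings that are not aligned. A block $w$ of one parsing would share at least $k/2$ letters with a block of the other, which is excluded. So both parsings use only $w_i$, contrary to primitivity. By Example \ref{codes}, some automorphism acts on $Q_k$ as the transposition of $\delta$ and $\delta_i$. Hence $\rho_k(G)$ contains the transposition of $\delta_1$ and $\delta_2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{separate}]
(i) Let $u$ be a word of $z$ that is not a word of $Z$. We claim that $z$ has arbitrarily long subwords $c$ which contain $u$ in their first or last third, and whose borders have bounded length.

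If $z$ is not uniformly recurrent, enlarge $u$ so that it is absent from arbitrarily long subwords of $z$. Take $c$ containing $u$ exactly once, as a prefix or a suffix. Its borders are shorter than $u$. If $z$ is uniformly recurrent, it suffices to find long subwords without borders. If there were none, the Lyndon factorization would give arbitrarily high powers of one word in $z$, and $z$ would be periodic. This proves the claim.

Let $n=|c|$ be large and $D=\lfloor n/10\rfloor$. Extend $c$ inside $z$ by $D$ letters on each side to a word $c_0$ of length $n+2D$. We choose distinct words $c_1,\ldots,c_4$, one at a time, by changing $c_0$ in the window $[l,n+2D-l)$, where $l=\lfloor(n+D)/2\rfloor$. Consider occurrences of $c_a$ and $c_b$ at distance $d>0$ such that the window of one meets the other. Then $d<n+2D-l$.

If $d>l$, the two windows miss the overlap of the two copies of $c$. In that case, and also if $a=b=0$, we get a border of $c$ of length $n-d>n/4$, which is impossible.

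If $d\le l$, each window lies inside the other occurrence. For $a>b$, the window of $c_a$ is then determined by $c_b$ and the relative position. For $a=b>0$, it is determined by $d$ and the part of $c_0$ to its left. So only $O(n)$ of the exponentially many parallel paths have to be excluded at each choice.

The five words thus satisfy the condition of Example \ref{markers}, and they all contain $u$. Their alternating group fixes $Z$ and moves $z$.

(ii) By Lemma \ref{generic}(iii) we may assume that $\delta$ is generic. Take $p\in W$ for $\delta$ with $N=9$, and five-element sets $V_1,V_2\subset W$ with $V_1\cap V_2=\{p\}$. These are circular codes, and $Y_{V_1}\cap Y_{V_2}=\delta$. So some $Y_{V_i}$ misses the periodic orbit of $T$, and hence misses $T$. For large $L$ the group $\Alt(V_i)^{(L)}$ fixes $T$ and moves $\delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{shift}]
Let $\log\nu$ be the entropy of $Y$, and let $k$ run through the multiples of $j$ and of the period of $Y$. There is $r$ such that $(\psi y)_i$ is determined by $i\bmod j$ and by $y$ on $[\pm i-r,\pm i+r]$. Suppose $\sigma^ky=y$ and $\psi y=\sigma^ny$ with $|n|\le k/2$.

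If the sign is $+$ and $|n|>r$, then $y$ is determined by $n$ and by $|n|+r$ consecutive letters. If the sign is $-$, one half of the circle determines its mirror image, so $y$ is determined by $n$ and by $k/2+O(r)$ consecutive letters. These cases account for $O(k\nu^{k/2})$ points, whereas the number of fixed points of $\sigma^k$ in $Y$ is comparable to $\nu^k$.

So the sign is $+$, and for some $|n|\le r$ the closed $\sigma^j$-invariant set $\{y:\psi y=\sigma^ny\}$ has full entropy. Since $(Y,\sigma^j)$ is an irreducible SFT, this set is $Y$.
\end{proof}

\begin{thebibliography}{BLR88}
\bibitem[Bar89]{Bar89} D. A. Barrington, Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$, \emph{J. Comput. System Sci.} 38 (1989).
\bibitem[BK87]{BK87} M. Boyle and W. Krieger, Periodic points and automorphisms of the shift, \emph{Trans. Amer. Math. Soc.} 302 (1987).
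\bibitem[BLR88]{BLR88} M. Boyle, D. Lind and D. Rudolph, The automorphism group of a shift of finite type, \emph{Trans. Amer. Math. Soc.} 306 (1988).
\bibitem[Boy08]{Boy08} M. Boyle, Open problems in symbolic dynamics, \emph{Contemp. Math.} 469 (2008).
\bibitem[ES]{ES} J. Epperlein and S. Schmieding, preprint on isomorphisms of stabilized automorphism groups of full shifts.
\bibitem[Hed69]{Hed69} G. A. Hedlund, Endomorphisms and automorphisms of the shift dynamical system, \emph{Math. Systems Theory} 3 (1969).
\bibitem[HKS22]{HKS22} Y. Hartman, B. Kra and S. Schmieding, The stabilized automorphism group of a subshift, \emph{Int. Math. Res. Not.} (2022).
\bibitem[Kop20]{Kop20} J. Kopra, Glider automorphisms and a finitary Ryan's theorem for transitive subshifts of finite type, \emph{Nat. Comput.} 19 (2020).
\bibitem[KR90]{KR90} K. H. Kim and F. W. Roush, On the automorphism groups of subshifts, \emph{Pure Math. Appl. Ser. B} 1 (1990).
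\bibitem[LM95]{LM95} D. Lind and B. Marcus, \emph{An introduction to symbolic dynamics and coding}, Cambridge University Press, 1995.
\bibitem[Lot83]{Lot83} M. Lothaire, \emph{Combinatorics on words}, Addison-Wesley, 1983.
\bibitem[Ore51]{Ore51} O. Ore, Some remarks on commutators, \emph{Proc. Amer. Math. Soc.} 2 (1951).
\bibitem[Rya]{Ryan} J. P. Ryan, The shift and commutativity, I and II, \emph{Math. Systems Theory} 6 (1972) and 8 (1974).
\bibitem[Sal22]{Sal22} V. Salo, Universal groups of cellular automata, \emph{Colloq. Math.} 169 (2022).
\bibitem[Sch22]{Sch22} S. Schmieding, Local $\mathcal P$ entropy and stabilized automorphism groups of subshifts, \emph{Invent. Math.} 227 (2022).
\bibitem[Zhe19]{Zhe19} T. Zheng, On rigid stabilizers and invariant random subgroups of groups of homeomorphisms, arXiv:1901.04428.
\end{thebibliography}

\end{document}
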